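\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\title{Singularities of bases of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the singularities of the base of a Lagrangian fibration of a singular projective symplectic variety in terms of their codimension $c$ alone. Log discrepancies are at least $c/6$, only finitely many singularities occur in each codimension, and for large $c$ the local fundamental group has order at most $6^{c-1}c!$. Both numerical bounds are attained. We also extend Kodaira's bound $6$ for the multiplicities of fiber components to all fibers in all dimensions.
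\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lagrangian fibrations}
Schwald proved that every fibration of a singular irreducible symplectic variety is an equidimensional Lagrangian fibration over a $\Q$-factorial klt base \cite[Theorem~3]{Sch20}. He left open which singular fibers and which bases occur, and he singled out the question of what the singularities of the base can be.

For irreducible symplectic manifolds the base is now known to be a projective space \cite{Hwa08,Ou19,HX22,Ope26}. For singular varieties it can be singular. It has quotient singularities, as follows from a recent theorem of Xu and Liu \cite{Xu26,Liu26}, see Proposition~\ref{quotient}. So the question is which finite groups appear. Fibered irreducible symplectic varieties form finitely many deformation classes in each fixed dimension \cite{EFGMS25}, but this gives no explicit restriction. We prove restrictions that are explicit, sharp and independent of the dimension. They do not require irreducibility.

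\begin{defi}[Lagrangian fibrations and local groups]\label{basic}\leavevmode
\begin{enumerate}
\item A \emph{symplectic variety} $(X,\omega)$ is a normal complex projective variety with a non-degenerate holomorphic $2$-form on $X_{\reg}$ that extends holomorphically to a resolution \cite{Bea00}. We write $\dim X=2n$.
\item A \emph{Lagrangian fibration} is a surjective morphism $f\colon X\to B$ with connected fibers onto a normal projective variety whose general fiber is Lagrangian.
\item For $b\in B$ write $(B,b)\cong(\C^n,0)/G$, where $G\subset\GL_n(\C)$ is finite and contains no complex reflection. We call $G$ the \emph{local group} at $b$. It is the local fundamental group of $B_{\reg}$. The \emph{codimension of the singularity} is the codimension $c$ of the fixed space of $G$. Thus the germ is the product of $\C^c/G$ and a smooth germ.
\item Let $e^{2\pi ix_1},\dots,e^{2\pi ix_r}$, with $0<x_j<1$, be the eigenvalues different from $1$ of an element $g\in G$. The $x_j$ are the \emph{exponents} of $g$.
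\item A tuple $(\alpha_1,\dots,\alpha_r)$ of positive rational numbers is \emph{cyclotomic} if
\[
\prod_{j=1}^r\big(z-e^{2\pi i\alpha_j}\big)\big(z-e^{-2\pi i\alpha_j}\big)\in\Z[z].
\]
\end{enumerate}
\end{defi}

The exponents of a finite order automorphism of an Abelian variety form a cyclotomic tuple, because the automorphism acts on the first integral cohomology.

\subsection{Main results}
Let $f\colon X\to B$ be any Lagrangian fibration of a symplectic variety. We denote log discrepancies by $A_B$ and $A_X$.

\begin{thm}[Discrepancies of the base]\label{discrepancy}
Let $E$ be a prime divisor over $B$ whose center has codimension $c$. Then
\[
A_B(E)\geq\frac{c}{6}.
\]
In particular all log discrepancies of $B$ are at least $1/3$. Isolated singularities of $B$ are canonical if $n\geq6$ and terminal if $n\geq7$.
\end{thm}

\begin{thm}[Multiplicities of the fibers]\label{fibers}
Let $F$ be a prime divisor over $X$ whose center maps onto a subvariety of codimension $c\geq1$ in $B$. Define $m_F\geq1$ by $\ord_F\big(f^*\C(B)^\times\big)=m_F\Z$. Then
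\[
A_X(F)\geq m_F\cdot\frac{c}{6}.
\]
In particular, let $Z\subsetneq B$ be a subvariety and $W$ a component of $f^{-1}(Z)$ that dominates $Z$. Then the orders along $W$ of the rational functions pulled back from $B$ have greatest common divisor at most $6$.
\end{thm}

When $Z$ is a divisor, this number is the multiplicity of $W$ in $f^*Z$. For smooth $X$ the bound $6$ is then part of the classification of general singular fibers by Kodaira, Matsushita and Hwang--Oguiso \cite{Kod63,Mat01,HO09,HO11}. Theorem~\ref{fibers} applies equally when $Z$ is a point.

\begin{thm}[Local groups of the base]\label{groups}
Let $G$ be the local group at a singularity of $B$ of codimension $c$.
\begin{enumerate}
\item\label{dominate} For every $1\neq g\in G$ with exponents $x_1,\dots,x_r$ there is a cyclotomic tuple $(\alpha_1,\dots,\alpha_r)$ with $\alpha_j\leq x_j$ for all $j$. Every eigenvalue of $g$ has order at most $\max\{m\mid\varphi(m)\leq2c\}$.
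\item\label{abelian} Every Abelian subgroup of $G$ has order at most $6^c$. Hence for each $c$ only finitely many singularities $\C^c/G$ occur, over all Lagrangian fibrations of all dimensions.
\item\label{order} There is an absolute constant $c_0$ such that $|G|\leq6^{c-1}c!$ if $c\geq c_0$.
\end{enumerate}
\end{thm}

Example~\ref{sharp} shows that the bounds in Theorems~\ref{discrepancy} and~\ref{fibers} are attained for every $c\geq2$. It also attains the bounds in parts \eqref{dominate} and \eqref{order} of Theorem~\ref{groups}.

For finite groups acting on Abelian varieties, estimates of this kind follow from the action on a lattice. See \cite{KL09} for exponents and \cite{Fri97} for group orders. In our situation the singular point may lie arbitrarily deep in the discriminant, so there is no Abelian fiber on which $G$ acts. Part~\eqref{dominate} is the substitute for the missing lattice.

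Our last result is global. Weighted projective spaces do occur as bases, for example $\PP(1^{15},2^6,3)$ in \cite{LLX24}. Let $\Delta\subset B$ be the union of the prime divisors over whose generic point $f$ is not smooth.

\begin{thm}[Weighted projective bases]\label{weights}
There is an absolute constant $W_0$ with the following property. Suppose that $B=\PP(w_0,\dots,w_n)$ with well-formed weights. Suppose also that for every weight $d$ the stratum
\[
B_d=\{z_i=0\text{ for all $i$ with }d\nmid w_i\}
\]
is not contained in $\Delta$. Then $w_i\leq W_0$ for all $i$.
\end{thm}

These theorems are not a classification. We do not determine the finite lists in Theorem~\ref{groups}, and we do not know whether the assumption on $\Delta$ in Theorem~\ref{weights} is needed.

\subsection{Outline of the paper}
Over the smooth locus of $f$, the symplectic form identifies the tangent bundle of $B$ with the Hodge bundle. The Hodge metric thereby becomes the special K\"ahler metric \cite{Fre99}. Section~\ref{methods} collects what we need about this metric and about the fibers of $f$.

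In Section~\ref{lattice} we compare three extensions of the cotangent bundle across the discriminant: the pullback from a local smooth cover of $B$, the dual of the extended Hodge bundle, and the logarithmic forms. They are nested in this order. The elementary divisors of the second inclusion reduce to the exponents of the monodromy. The key point is that sufficiently many of them are non-trivial, because all fibers of $f$ are isotropic.

Section~\ref{proofs} contains the proofs of the main results. Divisorial valuations suffice for Theorems~\ref{discrepancy} and~\ref{fibers}. The bound $6^c$ needs a valuation of rank $c$. The arithmetic lemmas are in the appendix.

Two of the ideas have precedents. The asymptotics of the special K\"ahler metric along a resolved discriminant were studied for smooth $X$ by Tosatti and Zhang \cite{TZ20}. For conical integrable systems, Caorsi--Cecotti and Argyres--Martone constrained the weights of the $\C^\times$-action by the integrality of the monodromy \cite{CC18,AM18}.

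\subsection{Conventions}
Varieties are irreducible and defined over $\C$. A prime divisor on a variety has log discrepancy $1$. As in \cite{Sch20}, we call $X$ \emph{irreducible symplectic} if $h^1(\cO_X)=0$ and $\omega$ spans the reflexive $2$-forms. We write $\varphi$ for Euler's function and $\mu_m$ for the group of $m$-th roots of unity.

\section{Methods}\label{methods}

We fix a Lagrangian fibration $f\colon X\to B$ and a resolution $\tilde X\to X$ that is an isomorphism over $X_{\reg}$. Let $\tilde f\colon\tilde X\to B$ be the induced map and $\tilde\omega$ the extension of $\omega$. Let $U\subset B_{\reg}$ be the largest open subset over which $f$ is smooth.

\subsection{Fibers of Lagrangian fibrations}

\begin{thm}[{\cite[Theorem~17 and the proof of Theorem~3]{Sch20}}]\label{schwald}
Every component of every fiber of $f$ has dimension $n$ and meets $X_{\reg}$. The set $U$ is non-empty, and the fibers over $U$ are Abelian varieties.\qed
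\end{thm}

We also need isotropy for subvarieties that lie over $X_{\sing}$. The argument is Matsushita's \cite{Mat00}.

\begin{lem}[Isotropy]\label{isotropy}
Let $h\colon T\to\tilde X$ be a holomorphic map from a connected complex manifold into a fiber of $\tilde f$. Then $h^*\tilde\omega=0$.
\end{lem}

\begin{proof}
The variety $X$ has rational singularities and trivial canonical sheaf. Hence $R^2\tilde f_*\cO_{\tilde X}\cong R^2\tilde f_*\cO_{\tilde X}(K_{\tilde X})$, and this sheaf is torsion-free \cite[Theorem~2.1]{Kol86}. The conjugate of $\tilde\omega$ defines a section of it. This section vanishes over $U$ and is therefore zero.

Let $W$ be the Zariski closure of $h(T)$ and $\tilde W$ a resolution of $W$. Since $W$ lies in a fiber, the conjugate of $\tilde\omega$ pulls back to zero in $H^2(\tilde W,\cO_{\tilde W})$. By Hodge symmetry $\tilde\omega$ vanishes on $W_{\reg}$. The preimage of $W_{\reg}$ is dense in $T$.
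\end{proof}

\subsection{Quotient singularities}
We use the following theorem of Xu \cite[Theorem~1.2(2)]{Xu26}, obtained independently by Liu \cite{Liu26}. A normal $n$-dimensional analytic germ that is the image of a smooth germ under a finite map is isomorphic to $(\C^n,0)/G$, for a finite linear group $G$ acting freely in codimension one. Xu applies it to smooth $X$ by taking a slice \cite[Corollary~1.3]{Xu26}. By Theorem~\ref{schwald} the same argument works in general.

\begin{pro}\label{quotient}
The base $B$ has quotient singularities.
\end{pro}

\begin{proof}
The fiber over $b\in B$ has dimension $n$ and contains a point $x\in X_{\reg}$. A general $n$-dimensional submanifold germ through $x$ meets the fiber only in $x$. It therefore maps finitely onto the normal germ $(B,b)$.
\end{proof}

By a \emph{uniformization} we mean a map $V\to V/G\subset B$, where $V\subset\C^n$ is an invariant ball and $G$ is a local group. It is \'etale over $B_{\reg}$.

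\subsection{The Hodge metric}\label{metric}
Let $\cF=f_*\Omega^1_{X/B}|_U$ be the Hodge bundle. For $b\in U$ and $v\in T_bB$, contracting $\omega$ with a lift of $v$ gives a holomorphic $1$-form $\theta_v$ on the fiber $X_b$. This defines an isomorphism
\begin{equation}\label{contraction}
T_U\xrightarrow{\ \sim\ }\cF,\qquad v\mapsto\theta_v.
\end{equation}
Fix a projective embedding of $X$ and let $\kappa$ be the Fubini--Study form. The Hodge metric is
\[
\|v\|^2=i\int_{X_b}\theta_v\wedge\overline{\theta_v}\wedge\kappa^{n-1}.
\]
Let $\kappa_0$ be the average of $\kappa|_{X_b}$ over all translations. It is a flat K\"ahler form in the same class. So $\|v\|$ is a multiple of the pointwise norm $|\theta_v|_{\kappa_0}$, with a factor that does not depend on $b$.

\begin{lem}[Lower bound for the metric]\label{bounded}
Let $u$ be a holomorphic function on a uniformization $V$. Then the dual Hodge norm of $du$, defined over $U$, is bounded near every point of $V$.
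\end{lem}

\begin{proof}
Let $X_V$ be the normalization of the closure of $f^{-1}(B_{\reg})\times_BV$ in $X\times_BV$. It is proper over $V$. As $f$ is equidimensional, $X_V$ is \'etale over $X_{\reg}$ outside a subset of codimension at least two. There we have the Hamiltonian vector field $\xi$ of $u$. It is tangent to the fibers, and it is translation invariant on the fibers over $U$.

For every affine coordinate $z$ of the ambient projective space, $\xi(z)$ extends holomorphically over the omitted subset, because $X_V$ is normal. Hence $|\xi|_\kappa$ is bounded over compact subsets of $V$. On a smooth fiber $|\xi|^2_{\kappa_0}$ is the average of $|\xi|^2_\kappa$, so it obeys the same bound. Finally,
\[
|du(v)|=|\theta_v(\xi)|\leq|\theta_v|_{\kappa_0}\,|\xi|_{\kappa_0}.\qedhere
\]
\end{proof}

\subsection{Degenerations of Abelian varieties}\label{degenerations}
Let $S$ be a small polydisc with coordinates $t_1,\dots,t_r,y_{r+1},\dots,y_n$, and let $D=\{t_1\cdots t_r=0\}$. Consider a polarized integral variation of Hodge structure of weight one on $S\setminus D$. Its monodromies $T_1,\dots,T_r$ are quasi-unipotent. Choose $M$ such that all $T_k^M$ are unipotent. Let $S'\to S$ be the cover $t_k=s_k^M$, with group $\Gamma=\mu_M^r$ and boundary $D'=\{s_1\cdots s_r=0\}$.

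The following facts are standard consequences of the nilpotent orbit theorem \cite{Sch73}.

\begin{thm}[Extension of the Hodge bundle]\label{orbit}
On $S'$ the Hodge bundle extends to a subbundle $\overline\cF$ of the canonical extension $\overline\cH$ of the flat bundle, with quotient $\overline\cF^\vee$. This extension commutes with pullback to other such polydiscs. Moreover:
\begin{enumerate}
\item\label{growth} In a frame of $\overline\cF$ near the center, the matrix $h$ of the Hodge metric satisfies
\[
C^{-1}\leq h\leq-C\log|s_1\cdots s_r|
\]
for some constant $C>0$.
\item\label{trace} The representation of $\Gamma$ on the central fiber of $\overline\cH$ has an integer valued character.\qed
\end{enumerate}
\end{thm}

For \eqref{growth}, recall that in a suitable frame $h$ is the imaginary part of a period matrix $\tau_0+\sum_kQ_k\log(s_k)/2\pi i$, with $\tau_0$ holomorphic and $Q_k\geq0$. The lower bound follows from the minimum principle for positive harmonic functions on punctured discs. For \eqref{trace}, the generators of $\Gamma$ act by the semisimple parts of the commuting integral matrices $T_k$.

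\section{The Hodge lattice}\label{lattice}

\subsection{Test charts}

\begin{defi}[Test charts and the Hodge lattice]\label{chart}
A \emph{test chart of depth $r$} is a holomorphic map $\rho\colon S\to B$, with $(S,D)$ as in Section~\ref{degenerations}, that maps $S\setminus D$ locally biholomorphically into $U$. We shrink $S$ around its center whenever necessary.

We apply Theorem~\ref{orbit} to $\rho^*R^1f_*\Z$. We take $M$ so divisible that $\rho$ lifts to a map $\rho'\colon S'\to V$ into a uniformization. The \emph{Hodge lattice} is $\cL=\overline\cF^\vee$. By \eqref{contraction} it is identified with $\Omega^1_{S'}$ on $S'\setminus D'$.
\end{defi}

The lift exists on $S'\setminus D'$ because $V\to V/G$ is a finite covering over $U$. It extends over $D'$ because it is bounded. For a component $E$ of $D'$, we write $\dim\rho'(E)$ for the generic rank of $\rho'|_E$.

\begin{pro}[Position of the Hodge lattice]\label{position}
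For every test chart we have
\[
\rho'^*\Omega^1_V\subset\cL\subset\Omega^1_{S'}(\log D').
\]
Regard the second inclusion as a map of vector bundles.
\begin{enumerate}
\item\label{rankdivisor} Along a component $E$ of $D'$ it has rank at most $\dim\rho'(E)$.
\item\label{rankstratum} Along $\{s_1=\dots=s_j=0\}$ it has rank at most $n-j$.
\end{enumerate}
\end{pro}

\subsubsection*{Proof of the first inclusion.}
Let $u$ be a coordinate on $V$. By Lemma~\ref{bounded} and Theorem~\ref{orbit}\eqref{growth}, the coefficients of $\rho'^*du$ in a frame of $\cL$ grow at most logarithmically. So they extend holomorphically.

\subsubsection*{Proof of the second inclusion.}
We show dually that \eqref{contraction} extends to a map
\[
\phi\colon T_{S'}(-\log D')\to\overline\cF.
\]
By Hartogs' theorem it suffices to do so near a general point $e$ of a component $E$ of $D'$.

Resolve the component of $\tilde X\times_BS'$ that dominates $S'$, without changing it over $S'\setminus D'$. We get a proper map $p\colon Y\to S'$, and we may assume that $p^{-1}(D')$ has simple normal crossings. Let $\omega_Y$ be the pullback of $\tilde\omega$. Since $e$ is general, all strata of $p^{-1}(E)$ are smooth over $E$ near $e$. So in suitable local coordinates
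\[
p(z_1,\dots,z_{n+1},y)=\Big(\prod z_i^{m_i},\,y\Big),
\]
where $y$ denotes coordinates along $E$.

Let $v$ be a local section of $T_{S'}(-\log D')$ at $e$. In these coordinates it lifts to holomorphic vector fields tangent to every component of $p^{-1}(E)$. A partition of unity gives a $C^\infty$ lift $\tilde v$ of type $(1,0)$ with the same tangency. For $s\notin E$ we have
\begin{equation}\label{integral}
\|v(s)\|^2=\int_{Y_s}i\,\iota_{\tilde v}\omega_Y\wedge\overline{\iota_{\tilde v}\omega_Y}\wedge\kappa^{n-1}.
\end{equation}
The integrand is a $C^\infty$ form on $Y$, and $p$ is proper and flat near $e$. Therefore the right side is continuous across $E$, where the fibers are counted with their multiplicities \cite[Theorem~3.3.2]{Kin71}. So $\|v\|$ is bounded. By the lower bound in Theorem~\ref{orbit}\eqref{growth}, the section $\theta_v$ extends to $\overline\cF$.

\subsubsection*{Proof of \eqref{rankdivisor}.}
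We may assume that $\rho'|_E$ has constant rank near $e$. Let $E_0\subset E$ be its fiber through $e$. The natural map $T_{S'}(-\log D')|_e\to T_eE$ is surjective with one-dimensional kernel. So the preimage $K$ of $T_eE_0$ has dimension $n-\dim\rho'(E)$. We show that $\phi$ kills $K$.

Suppose $v(e)\in K$, and let $F$ be a component of $p^{-1}(E)$. The manifold $F\cap p^{-1}(E_0)$ maps into one fiber of $\tilde f$. By Lemma~\ref{isotropy} the form $\omega_Y$ vanishes on it. Along $F\cap Y_e$ the field $\tilde v$ is tangent to this manifold. Hence $\iota_{\tilde v}\omega_Y$ restricts to zero on $F\cap Y_e$.

Thus the integral \eqref{integral} vanishes at $e$, and $\|v(s)\|\to0$ for $s\to e$. The lower bound in Theorem~\ref{orbit}\eqref{growth} now gives $\phi(v(e))=0$.

\subsubsection*{Proof of \eqref{rankstratum}.}
Blow up the stratum. Near a general point of the exceptional divisor we obtain a test chart of depth one. Its logarithmic forms and its Hodge lattice are the pullbacks of those on $S'$. Its boundary maps to $V$ through the stratum, which has dimension $n-j$. By \eqref{rankdivisor} the rank is at most $n-j$ on an open subset of the stratum, hence on all of it.\qed

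\subsection{Elementary divisors}
Order $\Z^r$ lexicographically. For a non-zero holomorphic germ $h=\sum_mh_m(y)s^m$ at the center of $S'$, let $\nu(h)$ be the smallest $m$ with $h_m\neq0$. This defines a valuation on the field of meromorphic germs. Let $R$ be its valuation ring.

Over $R$ every square matrix with non-zero determinant is equivalent to a unique matrix $\diag(s^{a_1},\dots,s^{a_n})$ with $a_1\geq\dots\geq a_n\geq0$ in $\Z^r$. We call the $a_i$ its \emph{elementary divisors}.

\begin{pro}[Elementary divisors of the Hodge lattice]\label{divisors}
Let $a_1\geq\dots\geq a_n$ be the elementary divisors of $\cL\subset\Omega^1_{S'}(\log D')$, and let $a'_1\geq\dots\geq a'_n$ be those of $\rho'^*\Omega^1_V\subset\Omega^1_{S'}(\log D')$.
\begin{enumerate}
\item\label{upper} We have $a_i\leq a_i'$ for all $i$.
\item\label{rational} For every $\gamma\in\Gamma$ the sum $\sum_i(\gamma^{a_i}+\gamma^{-a_i})$ is an integer.
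\item\label{lower} For $j\leq r$, the first $j$ entries of $a_j$ are not all zero.
\item\label{depthone} If $r=1$, then at least $n-\dim\rho'(D')$ of the numbers $\alpha_i=a_i/M$ are positive. The positive ones form a cyclotomic tuple.
\end{enumerate}
\end{pro}

\begin{proof}
\eqref{upper} Let $Q$ and $Q'$ be the cokernels over $R$ of the two inclusions. For $0\neq x\in R$, the number of $i$ with $a_i>\nu(x)$ is the minimal number of generators of $xQ$. The same holds for the $a_i'$ and $Q'$. By Proposition~\ref{position}, $xQ$ is a quotient of $xQ'$.

\eqref{rational} Choose a $\Gamma$-invariant frame of $\Omega^1_{S'}(\log D')$. Choose a frame of $\cL$ consisting of eigenvectors of $\Gamma$, with characters $\chi_i\in(\Z/M)^r$. In the matrix of the inclusion, all entries of the $i$-th column transform by $\chi_i$. So the non-zero ones have valuation congruent to $\chi_i$ modulo $M$.

Take an entry of smallest valuation as a pivot and clear its column by row operations. The multipliers are $\Gamma$-invariant elements of $R$, so every column keeps its character. Then clear the row of the pivot, which changes no other row. By induction the $a_i$ are congruent to the $\chi_i$, up to order. So the sum in \eqref{rational} is the character of the central fiber of $\cL\oplus\cL^\vee$. This equals the character of the central fiber of $\overline\cH$, and Theorem~\ref{orbit}\eqref{trace} applies.

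\eqref{lower} The first $j$ entries of $\nu$ define a coarser valuation. The elementary divisors for it are the corresponding truncations of the $a_i$. A holomorphic germ is a unit for this valuation exactly if it does not vanish identically on $\{s_1=\dots=s_j=0\}$. So the number of vanishing truncations is the generic rank of the inclusion along this stratum. It is at most $n-j$ by Proposition~\ref{position}\eqref{rankstratum}.

\eqref{depthone} The first claim follows in the same way from Proposition~\ref{position}\eqref{rankdivisor}. By \eqref{rational}, the roots of unity $e^{\pm2\pi i\alpha_1},\dots,e^{\pm2\pi i\alpha_n}$ have integral power sums. So the monic polynomial with these roots has rational, hence integral, coefficients. Omitting the indices with $\alpha_i=0$ divides it by a power of $z-1$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Discrepancies and multiplicities}
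Let $E$ be a prime divisor on a resolution $B'$ of $B$, with center of codimension $c$. A small polydisc $S\subset B'$ around a general point of $E$, with $E=\{t=0\}$, is a test chart of depth one. Put $\alpha(E)=\alpha_1+\dots+\alpha_n$. Proposition~\ref{divisors}\eqref{depthone} and Lemma~\ref{sine} in the appendix give
\begin{equation}\label{sixth}
\alpha(E)\geq\frac c6.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{discrepancy}]
Let $u_1,\dots,u_n$ be the coordinates of $V$. A tensor power of $du_1\wedge\dots\wedge du_n$ descends to a generator of a pluricanonical sheaf on $V/G$. So the pullback of this form to $S'$ vanishes to order $M\cdot A_B(E)$ as a logarithmic form. This order is also $\sum a_i'$. Proposition~\ref{divisors}\eqref{upper} gives $A_B(E)\geq\alpha(E)$, and we conclude by \eqref{sixth}.

For the remaining claims, note that $A_B(E)\geq c$ whenever the center of $E$ meets $B_{\reg}$. This is always the case if $c=1$.
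\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibers}]
The restriction of $\ord_F$ to $\C(B)$ is $m_F\ord_E$ for a prime divisor $E$ over $B$ \cite[Lemma~4.1]{BHJ17}. The center of $E$ has codimension $c$. Choose resolutions $X'\to B'$ of $X$ and $B$ that contain $F$ and $E$. Then $F$ maps onto $E$. Let $S\subset B'$ be as above, and let $v_1,\dots,v_n$ be a frame of $T_S(-\log E)$.

Contracting $\omega^n$ with lifts of the $v_i$ gives $\pm n!\,\theta_{v_1}\wedge\dots\wedge\theta_{v_n}$ on a smooth fiber. Computing with the flat form $\kappa_0$ shows that its squared $L^2$-norm is a constant multiple of the Gram determinant of the $v_i$. The determinant of $\phi$ vanishes to order $M\alpha(E)$ in $s$. So by Theorem~\ref{orbit}\eqref{growth}, the direct image of the measure $|\omega^n|^2$ on $S$ is at most a constant times
\[
|t|^{2\alpha(E)}\,\big|\log|t|\big|^n\,\Big|\frac{dt}{t}\wedge dy_2\wedge\dots\wedge dy_n\Big|^2.
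\]
Hence $|t|^{-2\lambda}|\omega^n|^2$ is integrable on the preimage of $S$ for every $\lambda<\alpha(E)$.

Near a general point of $F$ over $S$, with local equation $z$, this measure has density comparable to $|z|^{2(A_X(F)-1-m_F\lambda)}$. Integrability forces $m_F\lambda<A_X(F)$. Therefore $A_X(F)\geq m_F\,\alpha(E)\geq m_Fc/6$.

Now let $W$ and $Z$ be as in the theorem, with $Z$ of codimension $c$. Near a general point, $W$ coincides with $f^{-1}(Z)$, so it contains a fiber component through that point. By Theorem~\ref{schwald} it has codimension $c$ and meets $X_{\reg}$. The order along $W$ is $\ord_F$ for the divisor $F$ obtained by blowing up the generic point of $W$. It has $A_X(F)=c$, so $m_F\leq6$.
\end{proof}

\subsection{Local groups}
We prove Theorem~\ref{groups}. Let $V\to V/G$ be a uniformization at the given point. Let $\delta\neq0$ be a holomorphic function on $V$ that vanishes on the preimage of $B\setminus U$.

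\subsubsection*{Proof of \eqref{dominate}.}
Choose coordinates $u_1,\dots,u_n$ in which $g$ is diagonal, with the exponents $x_1\geq\dots\geq x_r$ in the first $r$ places. Consider
\[
\rho(t,y)=\big(t^{x_1},\,t^{x_2}y_2,\dots,t^{x_r}y_r,\,y_{r+1},\dots,y_n\big).
\]
A turn around $t=0$ applies $g$, so $\rho$ is a well defined holomorphic map to $V/G$. Near a general point of $\{t=0\}$ the pullback of $\delta$ has no zeros with $t\neq0$. There $\rho$ is a test chart of depth one, and $\dim\rho'(D')=n-r$.

The forms $t^{-x_j}du_j$ for $j\leq r$ and $du_j$ for $j>r$ are a frame of the logarithmic forms. So $a'_j=Mx_j$ for $j\leq r$ and $a'_j=0$ for $j>r$. By parts \eqref{upper} and \eqref{depthone} of Proposition~\ref{divisors}, exactly $r$ of the $\alpha_j$ are positive. They form a cyclotomic tuple with $\alpha_j\leq x_j$.

If $g$ has an eigenvalue of order $d>1$, then some power of $g$ has the exponent $1/d$. So there is a cyclotomic tuple of length at most $c$ with an entry at most $1/d$. The denominator $m$ of this entry is at least $d$. The $m$-th cyclotomic polynomial divides the polynomial of the tuple, so $\varphi(m)\leq2c$.

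\subsubsection*{Proof of \eqref{abelian}.}
Let $H\subset G$ be Abelian. Choose coordinates $u_1,\dots,u_c,y_{c+1},\dots,y_n$ on $V$ such that $H$ acts diagonally on the $u_j$ and trivially on the $y_j$. The lattice
\[
N=\{x\in\Q^c\mid\diag(e^{2\pi ix_1},\dots,e^{2\pi ix_c})\in H\}
\]
contains $\Z^c$ with index $|H|$. We use a basis of $N$ to construct a test chart of depth $c$.

Write $\delta=\sum_m\delta_m(y)u^m$, and let $m^0$ be the lexicographically smallest exponent that occurs. Choose a basis $b_1,\dots,b_c$ of $N$ of the form
\[
b_k=(b_{k1},\dots,b_{kk},0,\dots,0),\qquad b_{kk}>0.
\]
Then $\prod_kb_{kk}=1/|H|$. We may add arbitrary integers to the entries $b_{kj}$ with $j<k$, as $\Z^{k-1}\times0$ lies in the span of $b_1,\dots,b_{k-1}$. Doing so for $j=k-1,\dots,1$ in turn, we arrange that
\[
b_{kj}>\sum_{l>j}b_{kl}\,m_l^0\qquad\text{for all }j\leq k.
\]
For every exponent $m\neq m^0$ of $\delta$, the first non-zero entry of $m-m^0$ is at least $1$. So the numbers $\langle b_k,m-m^0\rangle$ are non-negative, and they are not all zero.

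Define $\rho$ by $u_j=\prod_{k\geq j}t_k^{b_{kj}}$, keeping the coordinates $y$. A turn around $t_k=0$ applies an element of $H$, so $\rho$ is a well defined map to $V/G$. Center it at a point $(0,y)$ with $\delta_{m^0}(y)\neq0$. By the choice of the $b_k$, the pullback of $\delta$ to $S'$ is a monomial times a unit. Hence $\rho$ is a test chart.

The forms $du_j/u_j$ and $dy_j$ are a frame of the logarithmic forms. Therefore
\[
a_j'=\nu(u_j)=M\cdot(0,\dots,0,b_{jj},\dots,b_{cj})\quad\text{for }j\leq c,\qquad a_j'=0\quad\text{for }j>c.
\]
Proposition~\ref{divisors}\eqref{upper} gives $0\leq a_j\leq a_j'$. So $a_j=0$ for $j>c$. For $j\leq c$, the first $j-1$ entries of $a_j$ vanish, and its $j$-th entry $a_{jj}$ is at most $Mb_{jj}$. By Proposition~\ref{divisors}\eqref{lower} this entry is positive.

Thus $a_1,\dots,a_c$ span a sublattice of $\Z^c$ of index $\prod a_{jj}$. Its image in the character group $(\Z/M)^c$ of $\Gamma$ has order at least
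\[
\frac{M^c}{\prod_ja_{jj}}\geq\frac1{\prod_jb_{jj}}=|H|.
\]
By Proposition~\ref{divisors}\eqref{rational} and Lemma~\ref{characters} in the appendix, this image has order at most $6^c$. Hence $|H|\leq6^c$.

By Jordan's theorem, every finite subgroup of $\GL_c(\C)$ has an Abelian normal subgroup whose index is at most a constant $J(c)$. So $|G|\leq6^cJ(c)$. There are only finitely many conjugacy classes of subgroups of bounded order in $\GL_c(\C)$.

\subsubsection*{Proof of \eqref{order}.}
Collins proved that one can take $J(c)=(c+1)!$ for $c\geq71$ \cite[Theorem~A]{Col07}. In particular we can take $J(j)\leq C\,(j+1)!$ for all $j$, with an absolute constant $C$. We assume that $c$ is large.

Let $H\subset G$ be an Abelian normal subgroup of index at most $(c+1)!$. Write $\C^c=V_1\oplus V_2$, where $V_1$ is the sum of the one-dimensional weight spaces of $H$ and $V_2$ is the sum of the others. The group $G$ preserves $V_2$ and permutes the weight lines in $V_1$. Put $j=\dim V_2$ and note that $j\neq1$.

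\emph{Case $j\geq c-1$.} There are $k\leq(c+1)/2$ weight spaces, and $H$ embeds into $(\R/\Z)^k$. If $|H|>13^k$, then two elements of $H$ lie in the same half-open cube of side $1/13$. Their quotient $g\neq1$ has all its exponents in $(0,1/13)\cup(12/13,1)$. So at least half of the exponents of $g$, or of $g^{-1}$, are smaller than $1/13$. This contradicts \eqref{dominate} and Lemma~\ref{sine}. Therefore
\[
|G|\leq13^{(c+1)/2}(c+1)!<6^{c-1}c!.
\]

\emph{Case $2\leq j\leq c-2$.} Apply Jordan's theorem to the image of $G$ in $\GL(V_2)$, and intersect with the subgroup that preserves each line in $V_1$. This gives an Abelian subgroup of $G$ of index at most
\[
(c-j)!\,J(j)\leq C\,c!\,\frac{j+1}{\binom cj}\leq\frac{2C}{c}\,c!\leq\frac{c!}6.
\]
Now \eqref{abelian} gives the claim.

\emph{Case $j=0$.} Here $G$ consists of monomial matrices. Let $H'$ be its diagonal subgroup. If $|G/H'|\leq c!/6$, we conclude by \eqref{abelian}. Otherwise $G/H'$ has index at most $5$ in the symmetric group, so it contains the alternating group. Then $H'$ is stable under even permutations of the entries, and all coordinates map $H'$ onto the same group $\mu_m$. As $H'$ contains no reflection, an element of $H'$ is determined by its first $c-1$ entries. So $|G|\leq m^{c-1}c!$, and it remains to show $m\leq6$.

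Take $d=\diag(d_1,\dots,d_c)\in H'$ with $d_1=e^{2\pi i/m}$, and let $1<l<c$. Dividing $d$ by a suitable permutation of $d$ under a $3$-cycle gives an element of $H'$ supported in three places, one of which carries $d_l/d_1$. Repeat this with a $3$-cycle through that place and two places outside the support. We get an element with the entries $d_l/d_1$ and $d_1/d_l$ and all other entries equal to $1$. An even permutation moves these two entries to the places $c$ and $l$.

Multiplying $d$ by these elements for all $l$ yields an element of $H'$ whose first $c-1$ entries equal $d_1$. If $m\geq7$, the sum of its exponents is smaller than $(c-1)/7+1$. By \eqref{dominate} and Lemma~\ref{sine} the sum is at least $(c-1)/6$. This is impossible for $c\geq43$.\qed

\medskip

Quotients of Abelian varieties show that our bounds are sharp.

\begin{ex}\label{sharp}
Let $G$ be a finite group of automorphisms of an $n$-dimensional Abelian variety $A$, fixing the origin and containing no reflection. Let $\bar A$ be the complex conjugate variety. An invariant Hermitian metric is a perfect bilinear pairing between $T_0A$ and $T_0\bar A$. It defines a $G$-invariant symplectic form on $A\times\bar A$. So $X=(A\times\bar A)/G$ is a symplectic variety \cite[Proposition~2.4]{Bea00}. The map $X\to B=A/G$ is a Lagrangian fibration with local group $G$ at the origin.

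Let $C$ be the elliptic curve with automorphism group $\mu_6$.
\begin{enumerate}
\item Take $A=C^n$ with $n\geq2$, and let $G=\mu_6$ act by scalars. Blowing up the origin gives a divisor with $A_B(E)=n/6$. Along the central fiber, the orders of the functions from $B$ are exactly the multiples of $6$.
\item Take $A=C^n$, and let $G$ consist of the monomial matrices of determinant one with non-zero entries in $\mu_6$. Then $|G|=6^{n-1}n!$.
\item Let $A$ have complex multiplication by $\Z[\mu_m]$, with $2n=\varphi(m)\geq4$, and let $G=\mu_m$. A generator has eigenvalues of order $m$.
\end{enumerate}
In (2) the variety $X$ is irreducible symplectic for $n\geq3$, because $T_0A$ is an irreducible representation without invariant alternating form. For $n\geq4$ we can achieve this in (1) too, by adding to $G$ the alternating group on $n+1$ letters in its standard representation. Multiplying $A$ by a factor with trivial action gives the same singularities in every larger dimension.
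\end{ex}

\subsection{Weighted projective bases}

\begin{proof}[Proof of Theorem~\ref{weights}]
Let $d=w_k$. A general point $b\in B_d$ lies in the chart $\{z_k=1\}/\mu_d$ and not on $\Delta$. Its local group is $\mu_d$, acting with the weights $w_i$ for $i\neq k$.

In a small uniformization $V$ at $b$, the preimage of $B\setminus U$ has codimension at least two. So the pullback of $R^1f_*\Z|_U$ is constant. The period matrix extends over $V$ by Hartogs' theorem, and its imaginary part stays positive definite by the minimum principle. The isomorphism \eqref{contraction} and its inverse extend as well. Hence $\mu_d$ acts on an integral Hodge structure of weight one whose $(1,0)$-part is $T_0V$. Taking traces gives
\[
\sum_{i=0}^n\big(\zeta^{w_i}+\zeta^{-w_i}\big)\in\Z\qquad\text{for all }\zeta\in\mu_d.
\]
This holds for every weight $d$, so Lemma~\ref{sieve} in the appendix bounds the weights.
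\end{proof}

\section*{Appendix}

We prove the three arithmetic statements used above. The first two are elementary facts about roots of unity, and the second is well known, cf.~\cite{Fri97}.

\begin{lem}[Size of cyclotomic tuples]\label{sine}
Let $(\alpha_1,\dots,\alpha_r)$ be a cyclotomic tuple with $r\geq1$, and let $x_j\geq\alpha_j$. Then $x_1+\dots+x_r\geq r/6$. Moreover, fewer than $r/2$ of the $x_j$ are smaller than $1/13$.
\end{lem}

\begin{proof}
The function $\psi(x)=2\sin\big(\pi\min(x,1/2)\big)$ is positive, non-decreasing and concave for $x>0$. It satisfies $\psi(x)\geq|1-e^{2\pi ix}|$, and it equals $2$ at positive integers.

Remove all factors $z-1$ from the polynomial of the tuple and evaluate at $1$. This shows that $\prod_{\alpha_j\notin\Z}|1-e^{2\pi i\alpha_j}|^2$ is a positive integer. Therefore
\[
\prod_j\psi(x_j)\geq\prod_j\psi(\alpha_j)\geq1.
\]
The inequality of the means and concavity give $\psi\big(\frac1r\sum x_j\big)\geq1$, that is, $\frac1r\sum x_j\geq1/6$. If at least half of the $x_j$ were smaller than $1/13$, the product would be at most $\big(4\sin(\pi/13)\big)^{r/2}<1$.
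\end{proof}

\begin{lem}[Rational characters]\label{characters}
Let $\chi_1,\dots,\chi_c$ be characters of a finite Abelian group such that $\sum(\chi_j+\chi_j^{-1})$ is integer valued. Then they generate a group of order at most $6^c$.
\end{lem}

\begin{proof}
The multiset of the $2c$ characters $\chi_j^{\pm1}$ is a union of Galois orbits. Each orbit consists of the $\varphi(m)$ generators of a cyclic group of some order $m$. So it suffices to check that $m\leq6^{\varphi(m)/2}$. This is clear for $m=2$ and $m=6$. For all other $m$ we have $m\leq\varphi(m)^2\leq6^{\varphi(m)/2}$.
\end{proof}

\begin{lem}[Weight systems with integral traces]\label{sieve}
There is an absolute constant $W_0$ with the following property. Let $w_0,\dots,w_n$ be positive integers with greatest common divisor one. Suppose that $\sum_i(\zeta^{w_i}+\zeta^{-w_i})\in\Z$ whenever $\zeta^{w_k}=1$ for some $k$. Then all $w_i\leq W_0$.
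\end{lem}

\begin{proof}
Suppose that there is a sequence of such systems, with arbitrary $n$, along which $W=\max w_i$ tends to infinity. We count a certain set of weights in two ways.

The orders of the $w_i$ in $\Z/W$ have least common multiple $W$. So the largest of these orders, say $e$, tends to infinity. By assumption the multiset $\{\pm w_i\bmod W\}$ is stable under $(\Z/W)^\times$. Hence for every $0<u<e$ prime to $e$, one of $uW/e$ and $(e-u)W/e$ is a weight. In a fixed interval $I\subset(0,1)$ of positive length, the number of such fractions $u/e$ is $|I|\varphi(e)$ up to an error bounded by the number of divisors of $e$. So it tends to infinity.

After passing to a subsequence, the probability measures $\frac1{n+1}\sum\delta_{w_i/W}$ converge weakly to a probability measure $\lambda$ on $[0,1]$. The function
\[
\Phi(x)=\int\cos(2\pi y/x)\,d\lambda(y)
\]
is real analytic for $x>0$ and tends to $1$ for $x\to\infty$. So its zeros are isolated. Choose an interval $I\subset[1/3,1/2]$ of positive length and $\varepsilon>0$ with $|\Phi|\geq2\varepsilon$ on $I\cup(1-I)$.

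Let $\mathcal D$ be the set of distinct weights $d$ with $d/W\in I\cup(1-I)$. We have just seen that $|\mathcal D|\to\infty$. The integrals converge to $\Phi$ uniformly on $[1/3,2/3]$, so eventually
\begin{equation}\label{large}
\Big|\frac1{n+1}\sum_i\cos(2\pi w_i/d)\Big|\geq\varepsilon\qquad\text{for all }d\in\mathcal D.
\end{equation}

The sum in \eqref{large} is rational, so it equals the average of its Galois conjugates. Let $e_i$ be the denominator of $w_i/d$. The Galois average of $\cos(2\pi w_i/d)$ has absolute value at most $1/\varphi(e_i)$. Choose $K$ such that $1/\varphi(m)\leq\varepsilon/2$ for $m>K$. By \eqref{large}, a proportion of at least $\varepsilon/2$ of the indices $i$ have $e_i\leq K$. For these indices $w_i/d$ lies in the finite set $P$ of fractions in $(0,3]$ with denominator at most $K$.

Hence for every $d\in\mathcal D$ some element of $dP$ equals $w_i$ for a proportion of at least $\varepsilon/(2|P|)$ of the indices. At most $2|P|/\varepsilon$ integers occur that often. So $|\mathcal D|\leq2|P|^2/\varepsilon$, a contradiction.
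\end{proof}

\end{document}
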